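\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\op{\operatorname}
\newcommand\Spec{\op{Spec}}
\newcommand\Proj{\op{Proj}}
\newcommand\Gal{\op{Gal}}
\newcommand\Aut{\op{Aut}}
\newcommand\GL{\op{GL}}
\newcommand\dlog{\op{dlog}}
\newcommand\age{\op{age}}
\newcommand\rank{\op{rank}}
\newcommand\len{\op{length}}
\newcommand\red{{\op{red}}}
\newcommand\bQ{\mathbf Q}
\newcommand\bZ{\mathbf Z}
\newcommand\bF{\mathbf F}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cG{\mathcal G}
\newcommand\cJ{\mathcal J}
\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}

\begin{document}

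\title{Minimal models of wildly ramified abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a complete discrete valuation ring with fraction field $K$ and residue characteristic $p\geq 37$, and let $A$ be an abelian variety over $K$, of any dimension and with any reduction. We prove that $A$ has ($\alpha$) a projective $\bQ$-factorial minimal dlt model, and ($\beta$) for each symmetric ample invertible sheaf, a distinguished log terminal minimal model $P$ on which the N\'eron model acts. For $p\geq 61$, the model $P$ is terminal if and only if the tame elements of inertia satisfy the Reid--Tai condition. The proofs rest on a new bound for the different of a wild group action, and do not use the minimal model program.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $R$ be a complete discrete valuation ring with uniformizer $s$, fraction field $K$ and residue field $k$ of characteristic $p\geq 0$, and put $S:=\Spec R$. Let $A$ be an abelian variety of dimension $g\geq 1$ over $K$, $\cL$ a symmetric ample invertible sheaf on $A$, and $\cG$ the N\'eron model of $A$. By a {\it model} of $A$ we mean a normal flat projective $S$-scheme $X$ with generic fiber $A$. We write $X_0$ for its closed fiber and $X_{\red}$ for $(X_0)_{\red}$. A model $X$ is called
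\begin{enumerate}
\item[(m1)] a {\it minimal dlt model} if $X$ is $\bQ$-factorial, $(X,X_{\red})$ is dlt and $K_X+X_{\red}\sim_{\bQ}0$;
\item[(m2)] a {\it log terminal minimal model} if $X$ is klt and $K_X\sim_{\bQ}0$;
\item[(m3)] a {\it minimal model} if $X$ is terminal and $K_X\sim_{\bQ}0$.
\end{enumerate}
These are the higher-dimensional substitutes for the models of Kodaira and N\'eron. They are conjectured to exist always. The minimal model program provides them when $p=0$, and when $g\leq 2$ and $p>5$; see \cite{Kol25,NX16,BMP23}.

For $p>0$ and arbitrary $g$, the known constructions require a hypothesis on the reduction. If $\cG$ is semiabelian, K\"unnemann \cite{K98} builds regular models by the method of \cite{Mum72,FC90}, and Mitsui and Nakamura \cite{MN,Nak24} build a distinguished model, the {\it cubical compactification}, which contains $\cG$ with complement of codimension at least two. If $A$ is tamely ramified, Bellardini and Smeets \cite{BS17} obtain a log smooth model from a Galois quotient of K\"unnemann's model. Tameness is automatic for $p>2g+1$, but for each $p$ wild ramification occurs in every dimension $g\geq(p-1)/2$.

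Here we allow wild ramification, under a bound on $p$ that is {\it independent of $g$}. Let $K'/K$ be a finite Galois extension over which $A$ has semiabelian reduction, with inertia group as small as possible (Lemma~\ref{lemma:field}). Let $\Gamma:=\Gal(K'/K)$, let $\Gamma_0\subset\Gamma$ be the inertia group, and let $P'$ be the cubical compactification attached to $(A_{K'},\cL_{K'})$. The group $\Gamma$ acts on $P'$, and we put $P:=P'/\Gamma$.

\begin{thm}\label{thm:main}
Suppose that $p\geq 37$, or that $|\Gamma_0|$ is invertible in $k$. Then
\begin{enumerate}
\item[(a)] $A$ has a minimal dlt model;
\item[(b)] $P$ is a log terminal minimal model of $A$ which depends only on $(A,\cL)$, and $(P,P_{\red})$ is log canonical with $K_P+P_{\red}\sim_{\bQ}0$;
\item[(c)] the translation action of $A$ extends to an action of $\cG$ on $P$;
\item[(d)] the log canonical places of $(P,P_{\red})$ are exactly the restrictions of those of $(P',P'_0)$.
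\end{enumerate}
\end{thm}

When $\cG$ is semiabelian, $P$ is the cubical compactification. Part (d) determines the divisorial points of the essential skeleton \cite{MuN15} of $A$: they are the images of those of $A_{K'}$.

Let $\tau\in\Gamma_0$ have order $m>1$ invertible in $k$; we call such an element {\it tame}. It acts on the $(g+1)$-dimensional cotangent space of the scheme $P'$ at the origin of the closed fiber. Given a primitive $m$-th root of unity $\zeta$, write the eigenvalues as $\zeta^{b_0},\dots,\zeta^{b_g}$ with $0\leq b_i<m$, and put $\age(\tau,\zeta):=\sum_i b_i/m$. Let $n(\tau)$ be the rank of $\tau-1$ on the cotangent space of the fiber $P'_0$ at the origin.

\begin{thm}\label{thm:terminal}
Suppose that $p\geq 61$, or that $|\Gamma_0|$ is invertible in $k$. Then $P$ is terminal (resp.\ canonical) if and only if $\age(\tau,\zeta)>1$ (resp.\ $\geq 1$) for every tame $\tau$ and every $\zeta$. In particular,
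\begin{enumerate}
\item[(a)] $P$ is a minimal model if $n(\tau)\geq 6$ for every tame $\tau$;
\item[(b)] if $p\geq 61$, then $A$ acquires a minimal model over the tame extension $K(s^{1/55440})$.
\end{enumerate}
\end{thm}

So the wild elements of $\Gamma_0$ impose no condition. The case $\Gamma_0=1$ says that the cubical compactification is terminal in every characteristic.

\begin{cor}\label{cor:global}
Let $C$ be a connected excellent Dedekind scheme whose residue characteristics are $0$ or at least $37$. Every abelian variety over the function field of $C$ has a normal flat projective model $P\to C$ such that $P$ is klt and $K_{P/C}$ is $\bQ$-linearly equivalent to the pullback of a $\bQ$-divisor on $C$.
\end{cor}

These results do not settle the existence conjecture completely. We leave open the wild case for $p\leq 31$, and we do not construct a {\it terminal} model over $K$ itself when $P$ is not terminal. Some bound on $p$ is needed for Theorem~\ref{thm:main}~(b), because $(P,P_{\red})$ can fail to be log canonical for $p=2,3,5,7$ (\S~\ref{sec:examples}).

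The difficulty is that a quotient by a $p$-group need not be log canonical, and that this cannot be tested on cyclic subgroups \cite{Yam18}. For $\bZ/p\bZ$, Yasuda \cite{Yas14,Yas19} showed that long Jordan blocks make the quotient mild, and in \cite{Yas24} he treated permutation actions. We borrow from him this principle and the idea of measuring a Galois-stable lattice against its invariant vectors. The new ingredient is the following. The different of a wild extension is at most the weighted degree of any polynomial in matrix coefficients that interpolates the delta function of the inertia group. For a group acting on a semiabelian variety, iterated commutators give such a polynomial of small degree.

The plan of the article is the following. In \S~\ref{sec:prelim} we collect what is needed on semiabelian reduction and on discrepancies. In \S~\ref{sec:aut} we study finite groups of automorphisms of semiabelian varieties, and in \S~\ref{sec:interp} we solve the interpolation problem. In \S~\ref{sec:different} we deduce the bound for the different (Theorem~\ref{thm:different}). Theorem~\ref{thm:main} and Corollary~\ref{cor:global} are proved in \S~\ref{sec:proof main}, and Theorem~\ref{thm:terminal} in \S~\ref{sec:proof terminal}. Examples are given in \S~\ref{sec:examples}.

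\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and convention}
We keep the notation of \S~\ref{sec:intro}, and rigidify $\cL$ at the origin. Groups act on schemes from the right, hence on functions and forms from the left. Automorphisms of a semiabelian variety $B$ respect the group law, and $V(B)$ denotes the cotangent space of $B$ at the origin. For odd $p$ we put
\[
h:=\frac{p-1}{2},\qquad c_p:=\frac{\lfloor h^2/4\rfloor}{p}.
\]
We have $c_{61}=225/61$. From $c_p\geq (h^2-1)/4p$ we get $c_p>2$ for $p\geq 37$, and $c_p>4$ for $p\geq 67$. Hence
\begin{equation}\label{eq:61}
(1-2/c_p)(h-1)\geq 13\qquad (p\geq 61).
\end{equation}

\subsection{The field of semiabelian reduction}
Let $\ell\neq p$ be a prime, $I\subset\Gal(K^{\op{sep}}/K)$ the inertia group, and $I'\subset I$ the set of elements acting unipotently on $V_\ell A$. By \cite[IX]{SGA7}, $I'$ is an open subgroup of $I$, normal in $\Gal(K^{\op{sep}}/K)$, and $A$ has semiabelian reduction over a finite separable extension if and only if the inertia group of that extension lies in $I'$.

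\begin{lemma}\label{lemma:field}
There is a finite Galois extension $K'/K$ with $I\cap\Gal(K^{\op{sep}}/K')=I'$. For any such $K'$, the group $\Gamma_0=I/I'$ acts faithfully on the identity component $G$ of the closed fiber of the N\'eron model of $A_{K'}$.
\end{lemma}
\begin{proof}
Choose an open normal subgroup $U$ of $\Gal(K^{\op{sep}}/K)$ with $U\cap I\subset I'$, and let $K'$ be the fixed field of $UI'$. As $I$-modules, $V_\ell G=(V_\ell A)^{I'}$, and $V_\ell A/V_\ell G$ is dual to a submodule of $V_\ell G$ by the orthogonality theorem \cite[IX]{SGA7}. So an element of $I$ acting trivially on $G$ is unipotent on $V_\ell A$, that is, lies in $I'$.
\end{proof}

The compositum of two such fields is unramified over both. We fix $K'$, enlarged by an unramified extension so that the torus part of $G$ is split. We write $R',s',k',S',\cG'$ for the objects over $K'$ corresponding to $R,s,k,S,\cG$. Let $F$ and $F'$ be the function fields of $A$ and $A_{K'}$, so that $\Gamma=\Gal(F'/F)$. Let $W\subset\Omega_{F'/K'}$ be the $R'$-module of invariant $1$-forms on $\cG'$, and $\omega$ a generator of $\bigwedge^gW$. The module $W$ is $\Gamma$-stable, and $W/s'W=V(G)$.

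\subsection{Log discrepancies}
We follow \cite{Kol13}. Canonical divisors are taken relative to $S$; over $S'$ this is harmless, since $\omega_{S'/S}$ is free. Divisorial valuations are normalized to have value group $\bZ$. We denote by $a(v;Z,D)$ the log discrepancy of $v$, that is, one plus its discrepancy. We call $v$ {\it vertical} if $v(s)>0$. Since $A$ is smooth, only vertical valuations need to be tested in Theorems~\ref{thm:main} and~\ref{thm:terminal}.

Let $q:Z'\to Z$ be a finite, generically separable morphism of normal integral schemes of finite type over $S$, with $K_{Z'}+D'=q^*(K_Z+D)$ $\bQ$-Cartier. Let $v'$ be a divisorial valuation over $Z'$ extending $v$, with ramification index $e$ and different exponent $d$. The Hurwitz formula at the divisor of $v'$ gives
\begin{equation}\label{eq:hurwitz}
e\cdot a(v;Z,D)=a(v';Z',D')-\delta,\qquad \delta:=d-e+1\geq 0.
\end{equation}

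\subsection{Two models over $S'$}

\begin{thm}[{\cite[Theorem 1.1]{MN}, \cite[Theorem 1.1]{Nak24}}]\label{thm:MN}
There are an irreducible flat projective Cohen--Macaulay $S'$-scheme $P'$ and an ample invertible sheaf $\cN$ on it with the following properties. The scheme $P'$ has generic fiber $A_{K'}$, and contains $\cG'$ as an open subscheme with complement of codimension $\geq 2$. The action of $\cG'$ on itself extends to $P'$. The sheaf $\cN|_{\cG'}$ is a cubical extension of a positive power of $\cL_{K'}$.
\end{thm}

By Serre's criterion $P'$ is normal and $P'_0$ is reduced. Hence
\begin{equation}\label{eq:proj}
P'=\Proj\bigoplus_{j\geq 0}H^0(\cG',\cN^{\otimes j}).
\end{equation}
A cubical extension is unique up to a unique isomorphism \cite[Lemma 2.13]{MN}. So $\Gamma$ acts on $(\cG',\cN|_{\cG'})$, and therefore on $P'$.

\begin{prop}\label{prop:X'}
There is a regular $\Gamma$-equivariant model $X'$ of $A_{K'}$ such that
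\begin{enumerate}
\item $X'_{\red}$ is a strict normal crossing divisor, and distinct components in the same $\Gamma$-orbit are disjoint;
\item $X'$ is log smooth over $S'$, and $W\otimes_{R'}\cO_{X'}\simeq\Omega^1_{X'/S'}(\log)$.
\end{enumerate}
\end{prop}
\begin{proof}
By \cite[Theorem 3.5]{K98}, in the form of \cite[Theorem 2.2]{BS17} (whose proof does not use tameness), there is a projective $\Gamma$-equivariant log smooth model $Z$ containing the identity component of $\cG'$. Its formal completion is the quotient of the completion of $\tilde G\times^T\tilde Z$ by a lattice acting freely by translations. Here $\tilde G$ is the Raynaud extension, $T$ is its torus part and $\tilde Z$ is a $T$-toric $S'$-scheme.

The invariant forms of $\tilde G$ trivialize the relative logarithmic differentials of $\tilde G\times^T\tilde Z$, and are preserved by translations. So this trivialization descends to the completion of $Z$, and algebraizes to $Z$. The global sections of $\Omega^1_{Z/S'}(\log)$ are invariant forms on $A_{K'}$ and give a basis along the unit section; hence they form $W$. Thus $Z$ satisfies (2), and (2) is preserved by log blow-ups.

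To achieve (1), apply the functorial desingularization by log blow-ups \cite{Niz06,IT14}, and then blow up the strata in order of increasing dimension \cite[7.2]{dJ96}.
\end{proof}

The form $\omega$ generates $\omega_{P'/S'}$, since it does so on $\cG'$. It also generates $\det\Omega^1_{X'/S'}(\log)=\omega_{X'/S'}(X'_{\red}-X'_0)$. Thus $\omega/s'$ has divisor $-P'_0$ on $P'$ and $-X'_{\red}$ on $X'$. For a vertical divisorial valuation $v'$ of $F'$ with valuation ring $O'$, we may therefore put
\begin{equation}\label{eq:a'}
a(v'):=a(v';X',X'_{\red})=a(v';P',P'_0)=\op{ord}_{v'}(\omega)+1-v'(s'),
\end{equation}
where the order is taken in the dualizing module $\omega_{O'/R'}$. By Proposition~\ref{prop:X'}~(1) we have $a(v')\geq 0$, and if $a(v')=0$, then the center of $v'$ on $X'$ is the generic point of a stratum of $X'_{\red}$.

\section{Automorphisms of semiabelian varieties}\label{sec:aut}

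In this section and the next, $B$ is a semiabelian variety over an algebraically closed field $\kappa$ of characteristic $p$.

\subsection{Wild automorphisms}

\begin{lemma}\label{lemma:wild}
Let $p$ be odd and $Q\subset\Aut(B)$ a finite $p$-group. There is a filtration of $B$ by $Q$-stable semiabelian subvarieties, with successive quotients $B_j$, such that the images $Q_j\subset\Aut(B_j)$ of $Q$ have the following properties.
\begin{enumerate}
\item The map $Q\to\prod_jQ_j$ is injective.
\item If $Q_j\neq 1$, then its center is cyclic. If $z$ is a central element of order $p$, there is an integer $r\geq 1$ with
\[
\dim V(B_j)\geq hr,\quad \dim\ker\bigl(z-1\mid V(B_j)\bigr)\leq r,\quad \log_p|Q_j|\leq\frac{pr}{p-1}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Take a maximal filtration. An element acting trivially on all $B_j$ is unipotent and of finite order in $\op{End}(B)\otimes\bQ$, hence trivial. This proves (1).

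By maximality, $B_j$ is a torus or an abelian variety, and a nonzero endomorphism of $B_j$ commuting with $Q_j$ is an isogeny. So the center of $Q_j$ lies in a field, and is cyclic. Moreover $z-1$ is an isogeny, so $\Phi_p(z)=0$, where $\Phi_p$ is the cyclotomic polynomial.

Choose a prime $\ell$ which is a primitive root modulo $p^2$. Let $\Lambda$ be the Tate module $T_\ell B_j$, on which $Q_j$ acts faithfully. The characteristic polynomial of $z$ on $\Lambda$ has integer coefficients, so it is $\Phi_p^{\,r}$ for some $r\geq 1$. Since $r(p-1)=\rank\Lambda\leq 2\dim B_j$, we get the first inequality.

The finite group scheme $\ker(z-1)$ has order $\Phi_p(1)^r=p^r$, so its cotangent space has dimension at most $r$. This space is the cokernel of $z-1$ on $V(B_j)$, which gives the second inequality.

The third is Minkowski's bound: $Q_j$ embeds in $\GL_{r(p-1)}(\bF_\ell)$, whose order has $p$-adic valuation $r+v_p(r!)\leq pr/(p-1)$.
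\end{proof}

\subsection{Tame automorphisms}
The following estimates are of the kind used in \cite{Reid87,KL09}. We write $\|x\|$ for the distance from a real number $x$ to $\bZ$, and $\varphi$ for Euler's function.

\begin{lemma}\label{lemma:tame}
Let $\tau\in\Aut(B)$ have order $m$ invertible in $\kappa$, and let $\zeta\in\kappa$ be a primitive $m$-th root of unity. Let $\zeta^{b_1},\dots,\zeta^{b_n}$ $(0<b_i<m)$ be the eigenvalues $\neq 1$ of $\tau$ on $V(B)$, with multiplicity. Then
\begin{enumerate}
\item $\tau$ has order $m$ on $V(B)$, and for each $m'\mid m$ the number of eigenvalues of order $m'$ is $0$ or at least $\varphi(m')/2$;
\item $\sum_i b_i/m\geq n/6$;
\item $\sum_i\|b_i/m\|\geq n/13$.
\end{enumerate}
\end{lemma}
\begin{proof}
Up to an isogeny of degree invertible in $\kappa$, $B$ is a product of subvarieties $B(m')$ $(m'\mid m)$ killed by $\Phi_{m'}(\tau)$. Put $r(m'):=2\dim B(m')/\varphi(m')$. This is an integer, and each primitive $m'$-th root of unity occurs at most $r(m')$ times in $V(B(m'))$. Indeed, for a torus $V$ is the character group tensored with $\kappa$; for an abelian variety $V\subset H^1_{\op{dR}}$, on which the characteristic polynomial of $\tau$ is a power of $\Phi_{m'}$. This gives (1).

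Let $E$ be the multiset consisting of $r(m')$ copies of each $x\in(0,1)$ with exact denominator $m'$, for all $m'>1$. It has $2n$ elements, is symmetric under $x\mapsto 1-x$, and contains the $n$ numbers $b_i/m$. We have
\[
\prod_{x\in E}2\sin\pi\|x\|=\prod_{m'>1}\Phi_{m'}(1)^{r(m')}\geq 1.
\]
By the inequality of means and the concavity of the sine, the mean of $\|x\|$ over $E$ is at least $1/6$. The $n$ smallest elements of $E$ have sum $\frac12\sum_{x\in E}\|x\|$, which proves (2).

Each factor above is at most $2$, so $\prod_i2\sin\pi\|b_i/m\|\geq 2^{-n}$. Hence $\sum_i2\pi\|b_i/m\|\geq n/2$, which proves (3).
\end{proof}

\section{Interpolation on a $p$-group}\label{sec:interp}

\subsection{Commutator maps}

\begin{lemma}\label{lemma:word}
Let $E$ be a finite $p$-group with cyclic center, $z$ a central element of order $p$, and $E_1\neq 1$ a subgroup. There are $n,\nu\geq 0$ and $y_1,\dots,y_n\in E$ such that
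\[
x\mapsto[\cdots[[x,y_1],y_2],\cdots,y_n]^{p^\nu}
\]
restricts to a surjective homomorphism $E_1\to\langle z\rangle$.
\end{lemma}
\begin{proof}
Let $1=Z_0\subset Z_1\subset\cdots$ be the upper central series, and let $n$ be minimal with $E_1\subset Z_{n+1}$. For $i\geq 1$ and $y\in E$, the map $x\mapsto[x,y]$ induces a homomorphism $Z_{i+1}/Z_i\to Z_i/Z_{i-1}$. As $y$ varies, these homomorphisms have trivial common kernel. So some $n$-fold commutator defines a homomorphism $Z_{n+1}\to Z_1$ which is nontrivial on $E_1$. Since $Z_1$ is cyclic, a suitable $p^\nu$-th power of it maps $E_1$ onto $\langle z\rangle$.
\end{proof}

\subsection{The degree of the delta function}
Let $p\geq 5$, let $Q\subset\Aut(B)$ be a finite $p$-group, and put $V:=V(B)$. Suppose given a basis $e_1,\dots,e_g$ of $V$ and integers $w_1,\dots,w_g$, called {\it weights}, such that
\begin{equation}\label{eq:unipotent}
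(\sigma-1)V^w\subset V^{w+1}\quad(\sigma\in Q,\ w\in\bZ),\qquad V^w:=\bigoplus_{w_i\geq w}\kappa e_i.
\end{equation}
Write $\sigma e_j=\sum_i\rho_{ij}(\sigma)e_i$. For $w_i>w_j$ we give the function $\rho_{ij}$ the degree $w_i-w_j$. Let $\cB_t$ be the space of functions $Q\to\kappa$ that are polynomials of degree $\leq t$ in these $\rho_{ij}$, with $\cB_t=0$ for $t<0$. Put $|w|:=\sum_i|w_i|$.

\begin{prop}\label{prop:interp}
The characteristic function of $1\in Q$ lies in $\cB_t$ for some integer $t\leq|w|/c_p$. If $Q\neq 1$, then the $w_i$ take at least $h$ distinct values.
\end{prop}
\begin{proof}
{\it Step 1.} Call a map $u:Q\to Q$ {\it admissible} if $\rho_{ij}\circ u\in\cB_{w_i-w_j}$ for all $i,j$. The identity and the constant maps are admissible by (\ref{eq:unipotent}). By the formula for the product of matrices, a pointwise product of admissible maps is admissible. Inverses are powers, so every map built from commutators with constants and from powers is admissible. If $u$ is admissible, $x\in V^w$, and $\lambda$ is a linear form vanishing on $V^{w+\gamma+1}$, then
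\begin{equation}\label{eq:coeff}
\bigl(\sigma\mapsto\lambda(u(\sigma)x)\bigr)\in\cB_\gamma.
\end{equation}

{\it Step 2.} The filtration of Lemma~\ref{lemma:wild} induces a $Q$-stable filtration of $V$ with quotients $V_j:=V(B_j)$. Write $V_j=U/U'$ with $U'\subset U\subset V$, and let $V_j^w$ be the image of $U\cap V^w$. The weights of $V_j$ are the integers $w$, counted $\dim V_j^w/V_j^{w+1}$ times. As $j$ varies, they partition the multiset $\{w_i\}$.

Fix $j$ with $Q_j\neq 1$, and let $z$ and $r$ be as in Lemma~\ref{lemma:wild}. Since $hr>r$, we have $z\neq 1$ on $V_j$. Let $\gamma\geq 1$ be the largest integer with $(z-1)V_j^w\subset V_j^{w+\gamma}$ for all $w$.

The kernel of $z-1:V_j^w\to V_j^{w+\gamma}$ has dimension at most $r$. So each interval $[w,w+\gamma)$ contains at most $r$ weights of $V_j$. If these weights are $n_1\leq n_2\leq\cdots$, then $n_{i+r}\geq n_i+\gamma$. Since $\dim V_j\geq hr$, we obtain $r$ disjoint chains
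\[
n_i,\ n_{i+r},\ \dots,\ n_{i+(h-1)r}\qquad(1\leq i\leq r)
\]
with gaps $\geq\gamma$. This proves the last assertion of the proposition. Pair the first term of a chain with the last, the second with the last but one, and so on. We get
\begin{equation}\label{eq:chain}
\sum_i|n_i|\geq r\gamma\bigl((h-1)+(h-3)+\cdots\bigr)=r\gamma\lfloor h^2/4\rfloor=c_p\cdot pr\gamma.
\end{equation}

{\it Step 3.} By the maximality of $\gamma$, there are $w$ and $x\in U\cap V^w$ whose image $\bar x$ satisfies $(z-1)\bar x\notin V_j^{w+\gamma+1}$. Choose a linear form $\lambda$ on $V$ which vanishes on $U'+V^{w+\gamma+1}$ and takes the value $1$ on $(z-1)\bar x$. Since $(z-1)^2\bar x\in V_j^{w+2\gamma}\subset V_j^{w+\gamma+1}$, we have
\[
\lambda(z^i\bar x-\bar x)=i\qquad(i\in\bF_p).
\]

Let $E_1\neq 1$ be a subgroup of $Q_j$. Take the map given by Lemma~\ref{lemma:word}, and lift the $y_i$ to $Q$. This yields an admissible map $u$. By (\ref{eq:coeff}), the function $f(\sigma):=\lambda(u(\sigma)x-x)$ lies in $\cB_\gamma$. On the preimage of $E_1$ in $Q$, it is induced by a surjective homomorphism $E_1\to\bF_p$.

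Start with $E_1=Q_j$, replace $E_1$ by the kernel of this homomorphism, and repeat. We obtain $\log_p|Q_j|$ functions $f\in\cB_\gamma$ such that $\prod_f(1-f^{p-1})$ is the characteristic function of $\ker(Q\to Q_j)$. Its degree is at most
\[
(p-1)\gamma\log_p|Q_j|\leq pr\gamma\leq\frac1{c_p}\sum_i|n_i|
\]
by Lemma~\ref{lemma:wild} and (\ref{eq:chain}). The product of these functions over all $j$ with $Q_j\neq 1$ is the characteristic function of $1$, and has degree at most $|w|/c_p$.
\end{proof}

\section{A bound for the different}\label{sec:different}

Fix a vertical divisorial valuation $v'$ of $F'$, with valuation ring $O'$, uniformizer $\varpi$ and residue field $\kappa$. Let $v$ be the valuation of $F$ below $v'$, and let $e,d,\delta$ be as in (\ref{eq:hurwitz}). Let $H\subset\Gamma_0$ be the inertia group of $v'$, and $O:=O'\cap F'^H$. The extension $O'/O$ is finite, with the same $e$ and $d$ as $v'/v$, and with purely inseparable residue extension. Define
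\[
\theta:H\to\kappa^\times,\qquad\theta(\sigma):=\sigma(\varpi)/\varpi \bmod\varpi.
\]
Its kernel $Q$ is a $p$-group (trivial if $p=0$), and its image is cyclic of order $m$ invertible in $\kappa$. The integer $e$ equals $m$ or $m$ times a power of $p$.

\subsection{Three lattices of differentials}
In the $g$-dimensional $F'$-vector space $\Omega_{F'/K'}$, consider the $O'$-modules
\[
M:=O'W,\qquad N':=\sum_{f\in F'^\times}O'\dlog f,\qquad N:=\sum_{f\in(F'^H)^\times}O'\dlog f.
\]
They are $H$-stable and span $\Omega_{F'/K'}$. Note that $dO'\subset N'$ and $dO\subset N$, since $x$ or $1+x$ is a unit for every $x\in O'$. Clearly $N\subset N'$. Also $M\subset N'$, by Proposition~\ref{prop:X'}~(2) at the center of $v'$. The next lemma is a form of the relation between weights and the different; compare \cite{Tem16}.

\begin{lemma}\label{lemma:lattices}
The modules $M,N,N'$ are lattices, and
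\begin{enumerate}
\item $\len(N'/M)\leq a(v')$;
\item $\len(N'/N)\leq\delta$;
\item if $a(v')=0$ and $v'(s')=1$, then $O'$ is essentially smooth over $R'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $O_1$ be either $R'$ or $O$, and let $g_1=g$ or $g_1=0$ accordingly. Write a uniformizer $t$ of $O_1$ as $u\varpi^b$ with $u\in O'^\times$. Choose $x_1,\dots,x_n$ so that $O'$ is a localization of $O_1[\varpi,u^{\pm1},x_1,\dots,x_n]$. The ring
\[
D:=O_1[T,U^{\pm1},X_1,\dots,X_n]/(UT^b-t)
\]
is regular. So $O'$ is the quotient of a localization of $D$ by a regular sequence $f_1,\dots,f_c\in D$, where $c=n+1-g_1$. Using $dU=-bU\dlog T$, express the $df_i$ as $D$-linear combinations of $\dlog T,dX_1,\dots,dX_n$. Let $J$ be the resulting $c\times(n+1)$ matrix, with entries mapped to $O'$.

The module $\omega_{D/O_1}$ is generated by $T^{1-b}\dlog T\wedge dX_1\wedge\cdots\wedge dX_n$. By adjunction, $\omega_{O'/O_1}$ is generated by $\varpi^{1-b}\phi$, where the $g_1$-form $\phi$ is determined by
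\[
df_1\wedge\cdots\wedge df_c\wedge\phi=\dlog T\wedge dX_1\wedge\cdots\wedge dX_n.
\]
The wedge product of any $g_1$ of the forms $\dlog\varpi,dx_1,\dots,dx_n$ is, up to sign, $\phi$ times the complementary maximal minor of $J$.

First let $O_1=R'$. Then $N'$ is generated by $\dlog\varpi$ and the $dx_i$. So $N'$, and with it $M$ and $N$, is a lattice, and $\bigwedge^gN'\subset O'\phi$. By (\ref{eq:a'}) we have $a(v')=v'(\omega/\phi)$, and (1) follows. If $a(v')=0$, then a maximal minor of $J$ is a unit. If moreover $b=1$, then $D=R'[U^{\pm1},X_1,\dots,X_n]$ and $\dlog T=-\dlog U$, so (3) follows from the Jacobian criterion.

Now let $O_1=O$, so that $b=e$ and $\phi=1/\det J$. Since $\omega_{O'/O}$ is the inverse different, $d=e-1+v'(\det J)$, that is, $v'(\det J)=\delta$. The module $N$ contains $dO$ and $\dlog t$. Hence $N'/N$ is generated by $\dlog\varpi$ and the $dx_i$, and these generators satisfy the relations given by the rows of $J$. This proves (2).
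\end{proof}

By the theory of elementary divisors, there are a basis $e_1,\dots,e_g$ of $M$ and integers $w_i$ such that the $\varpi^{-w_i}e_i$ form a basis of $N$. The sum of the positive $w_i$ is the length of $(M+N)/M$, and the sum of the absolute values of the negative ones is the length of $(M+N)/N$. Since $M+N\subset N'$, Lemma~\ref{lemma:lattices} gives
\begin{equation}\label{eq:w upper}
|w|=\sum_i|w_i|\leq a(v')+\delta.
\end{equation}

\subsection{Matrix coefficients and the trace}
The group $H$ acts $\kappa$-linearly on $M/\varpi M=V(G)\otimes_{k'}\kappa$, through its action on $G$. Let $(\rho_{ij})$ be the matrix of this action in the basis $(e_i)$.

\begin{lemma}\label{lemma:trace}
\begin{enumerate}
\item We have $\rho_{ij}=0$ if $w_i<w_j$, or if $w_i=w_j$ and $i\neq j$. Also $\rho_{ii}=\theta^{w_i}$. In particular, (\ref{eq:unipotent}) holds for $Q$.
\item If the characteristic function of $1\in Q$ is a polynomial over $\kappa$ of degree $\leq t$ in the $\rho_{ij}$ $(w_i>w_j)$, then $d\leq t+m-1$.
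\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cA$ be the ring of functions $H\to O'$ of the form $\sigma\mapsto\sum_\nu x_\nu\sigma(y_\nu)$ with $x_\nu,y_\nu\in O'$. Since $\op{Tr}(\varpi^{-d}O')\subset O$, we have
\begin{equation}\label{eq:trace}
\sum_{\sigma\in H}f(\sigma)\,\sigma(\varpi)^{-d}\in O'\qquad(f\in\cA).
\end{equation}

The lattice $N$ is generated by $H$-invariant forms, so it has an $H$-invariant basis. Let $\beta\in\GL_g(O')$ express the basis $(\varpi^{-w_i}e_i)$ in terms of it. Then $\sigma$ acts on $(\varpi^{-w_i}e_i)$ by the matrix $u(\sigma):=\beta^{-1}\sigma(\beta)$. Its entries belong to $\cA$, and $u(\sigma)\equiv 1 \bmod\varpi$ because $H$ acts trivially on $\kappa$. Therefore
\[
\sigma e_j=\Bigl(\frac{\sigma(\varpi)}{\varpi}\Bigr)^{w_j}\sum_i\varpi^{w_j-w_i}u_{ij}(\sigma)\,e_i.
\]
This proves (1). It also shows that, for $w_i>w_j$, the function $\varpi^{w_j-w_i}u_{ij}\in\varpi^{-(w_i-w_j)}\cA$ is $O'$-valued and reduces to $\rho_{ij}$ on $Q$.

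Under the hypothesis of (2) we thus obtain an $O'$-valued function $f_1\in\varpi^{-t}\cA$ whose reduction restricts to the characteristic function of $1$ on $Q$. The function
\[
f_2(\sigma):=\frac1m\sum_{i=0}^{m-1}\Bigl(\frac{\sigma(\varpi)}{\varpi}\Bigr)^{i}
\]
lies in $\varpi^{1-m}\cA$ and reduces to the characteristic function of $Q$. Hence
\[
\sum_{\sigma\in H}f_1(\sigma)f_2(\sigma)\Bigl(\frac{\varpi}{\sigma(\varpi)}\Bigr)^{d}\equiv 1 \bmod\varpi.
\]
By (\ref{eq:trace}), this unit lies in $\varpi^{d-t-m+1}O'$. So $d\leq t+m-1$.
\end{proof}

\subsection{The bound}

\begin{thm}\label{thm:different}
If $Q=1$, then $\delta=0$. If $p\geq 37$, then
\begin{equation}\label{eq:main}
c_p\,(\delta+e-m)\leq|w|\leq a(v')+\delta.
\end{equation}
Consequently, under the hypothesis of Theorem~\ref{thm:main}, we have $a(v')-\delta\geq 0$, with equality if and only if $a(v')=0$.
\end{thm}
\begin{proof}
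We have $d-m+1=\delta+e-m$ and $e\geq m$. If $Q=1$, apply Lemma~\ref{lemma:trace}~(2) with $t=0$.

Let $p\geq 37$. The group $Q$ acts faithfully on $G_{\bar\kappa}$ by Lemma~\ref{lemma:field}, and satisfies (\ref{eq:unipotent}). Proposition~\ref{prop:interp} gives an interpolating polynomial of degree $t\leq|w|/c_p$ over $\bar\kappa$. Its existence is the solvability of a linear system over $\kappa$, so there is one over $\kappa$. Now Lemma~\ref{lemma:trace}~(2) and (\ref{eq:w upper}) give (\ref{eq:main}).

It follows that $0\leq\delta\leq a(v')/(c_p-1)$. Since $c_p>2$, the last assertion holds.
\end{proof}

\begin{rem}
If $G$ is a torus, then $\dim V(B_j)=2hr$ in Lemma~\ref{lemma:wild}, so $h$ may be replaced by $p-1$ throughout. Since $(p-1)^2/4>2p$ for $p\geq 11$, Theorem~\ref{thm:main} holds for $p\geq 11$ when $A$ is potentially totally degenerate.
\end{rem}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof main}

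\subsection{Inertia along the strata}

\begin{lemma}\label{lemma:free}
\begin{enumerate}
\item For any $p$, the inertia group of $\Gamma$ at each generic point of $P'_0$ is trivial.
\item Under the hypothesis of Theorem~\ref{thm:main}, the inertia group of $\Gamma$ at the generic point $x$ of each stratum of $X'_{\red}$ is trivial.
\end{enumerate}
\end{lemma}
\begin{proof}
In both cases the inertia group lies in $\Gamma_0$.

(1) An element fixing a component of $\cG'_0$ pointwise acts trivially on $G$, since that component is a $G$-torsor. By Lemma~\ref{lemma:field} it is trivial.

(2) Suppose that the inertia group at $x$ contains an element $\sigma$ of prime order. Let $t_1,\dots,t_c$ be local equations of the components through $x$; they generate the maximal ideal of $\cO_{X',x}$. By Proposition~\ref{prop:X'}~(1), $\sigma t_i=u_it_i$ for units $u_i$.

The fiber of $\Omega^1_{X'/S'}(\log)$ at $x$ is spanned by the $\dlog t_i$ and the $df$ $(f\in\cO_{X',x})$. The class of $df$ depends only on $f$ modulo the $t_i$, so it is fixed by $\sigma$. Also $(\sigma-1)\dlog t_i=du_i/u_i$. Hence $(\sigma-1)^2=0$ on this fiber, which is $V(G)\otimes_{k'}k(x)$ by Proposition~\ref{prop:X'}~(2).

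If the order of $\sigma$ is not $p$, then $\sigma$ is also semisimple. So it is trivial on $V(G)$, contrary to Lemma~\ref{lemma:tame}~(1). If the order is $p$, then $p\geq 37$. Lemma~\ref{lemma:wild} for $\langle\sigma\rangle$ gives a subquotient of $V(G)$ of dimension $\geq hr>2r$ on which $\sigma$ has at most $r$ Jordan blocks. This contradicts $(\sigma-1)^2=0$.
\end{proof}

\subsection{The quotients}
Put $X:=X'/\Gamma$. Both $X$ and $P$ are models of $A$. Let $q:Z'\to Z$ be either of the two quotient morphisms. It is \'etale on the generic fiber, hence \'etale in codimension one by Lemma~\ref{lemma:free}. Thus $K_{Z'}=q^*K_Z$ and $Z'_{\red}=q^*Z_{\red}$.

Pushing forward the relation $K_{Z'}+Z'_{\red}\sim 0$, we get $|\Gamma|(K_Z+Z_{\red})\sim 0$. Since $P'_{\red}=\op{div}(s')$, we also get $P_{\red}\sim_{\bQ}0$ and $K_P\sim_{\bQ}0$. By (\ref{eq:hurwitz}) and (\ref{eq:a'}), for every vertical $v$,
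\begin{align}
a(v;X,X_{\red})=a(v;P,P_{\red})&=\frac{a(v')-\delta}{e},\label{eq:down}\\
a(v;P,0)&=\frac{a(v')-\delta+v'(s')}{e}.\label{eq:down0}
\end{align}
The formulas for $P$ use only Lemma~\ref{lemma:free}~(1), and so hold for every $p$.

\subsection{Completion of the proof}
By Theorem~\ref{thm:different}, the number (\ref{eq:down}) is nonnegative, and vanishes exactly when $a(v')=0$. So both pairs are log canonical, and (d) holds. The number (\ref{eq:down0}) is positive, so $P$ is klt.

We prove (a). The scheme $X$ is $\bQ$-factorial, being a finite quotient of a regular scheme. Suppose that $a(v;X,X_{\red})=0$. Then $a(v')=0$, so the center $x$ of $v'$ is the generic point of a stratum. By Lemma~\ref{lemma:free}~(2), $q$ is \'etale at $x$. By Proposition~\ref{prop:X'}~(1), the preimage of a component of $X_{\red}$ has at most one component through $x$. Hence $(X,X_{\red})$ is a strict normal crossing pair at the center $q(x)$ of $v$. This shows that $(X,X_{\red})$ is dlt.

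Next we complete (b). By (\ref{eq:proj}), $P$ is the $\Proj$ of the ring of $\Gamma$-invariants in $\bigoplus_jH^0(\cG',\cN^{\otimes j})$. Replacing $\cN$ by a power does not change $P$. Neither does an unramified enlargement of $K'$, since N\'eron models and cubical extensions commute with \'etale base change. So $P$ depends only on $(A,\cL)$.

Finally we prove (c). The N\'eron mapping property gives a homomorphism $\cG\times_SS'\to\cG'$, and hence a morphism $\cG\times_SP'\to P'$. It is $\Gamma$-equivariant for the trivial action on $\cG$, as one checks on the generic fiber. Since $\cG$ is $S$-flat, $(\cG\times_SP')/\Gamma=\cG\times_SP$. We obtain a morphism $\cG\times_SP\to P$. It is an action because it is one on the generic fiber. \qed

\subsection{Proof of Corollary~\ref{cor:global}}
Let $K$ now be the function field of $C$, and choose $\cL$ on $A$ as before. The pair $(A,\cL)$ extends to a polarized abelian scheme over the complement of a finite set $\Sigma\subset C$. For $x\in\Sigma$, let $P_x$ be the model of Theorem~\ref{thm:main}~(b) over $\hat\cO_{C,x}$. For a sufficiently divisible $n$, it is the $\Proj$ of a finitely generated graded algebra whose $j$-th piece is a lattice in $H^0(A,\cL^{\otimes nj})\otimes_K\hat K_x$.

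Such a lattice is the completion of a unique $\cO_{C,x}$-lattice. So these algebras glue with the section algebra of the abelian scheme to a graded $\cO_C$-algebra, which is finitely generated by faithful flatness. Let $P$ be its $\Proj$. It is normal, and its base change to $\hat\cO_{C,x}$ is $P_x$.

By excellence, base change to $\hat\cO_{C,x}$ preserves the normality of any birational model of $P$. It also preserves the fiber over $x$ and the relative dualizing sheaf. Hence $K_{P/C}$ is $\bQ$-Cartier and $P$ is klt. The divisor of an invariant $g$-form is vertical, and over each $x$ it is a rational multiple of the fiber, because $K_{P_x}\sim_{\bQ}0$. \qed

\section{Proof of Theorem~\ref{thm:terminal}}\label{sec:proof terminal}

For a tame $\tau$, we number the eigenvalues so that $\zeta^{b_0}$ is the eigenvalue on $s'$ modulo $s'^2$, and $\zeta^{b_1},\dots,\zeta^{b_g}$ are those on $V(G)$. Note that $b_0\neq 0$.

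\subsection{Sufficiency}
Let $v$ be a vertical divisorial valuation, exceptional over $P$. We use the notation of \S~\ref{sec:different} and the formula (\ref{eq:down0}). We show that either $a(v;P,0)>1$, or $a(v;P,0)\geq\age(\tau,\zeta)$ for some tame $\tau$ and some $\zeta$.

\smallskip
\noindent{\it Case 1: $H=1$.} Here $a(v;P,0)=a(v')+v'(s')$. If this integer is $1$, then $O'$ is essentially smooth over $R'$ by Lemma~\ref{lemma:lattices}~(3). By the N\'eron mapping property, $v'$ is centered on $\cG'$. Since $\cG'$ is smooth over $S'$ and $a(v')=0$, the valuation $v'$ is that of a component of $\cG'_0$. This is impossible, as $v$ is exceptional. So $a(v;P,0)\geq 2$.

\smallskip
\noindent{\it Case 2: $Q=1$ and $H\neq 1$.} Let $\tau$ generate $H$, and put $\zeta:=\theta(\tau)$. We have $e=m$ and $\delta=0$, so $N=N'\supset M$. Thus $w_i\geq 0$ and $\sum_iw_i\leq a(v')$. By Lemma~\ref{lemma:trace}~(1), the eigenvalues of $\tau$ on $V(G)$ are the $\zeta^{w_i}$. Its eigenvalue on $s'$ is $\zeta^{v'(s')}$. Hence
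\[
a(v;P,0)\geq\frac1m\Bigl(v'(s')+\sum_iw_i\Bigr)\geq\age(\tau,\zeta).
\]

\smallskip
\noindent{\it Case 3: $Q\neq 1$.} Then $p\geq 61$. Since $v'(s')>0$, it suffices to prove $a(v')-\delta\geq e$. By (\ref{eq:main}),
\[
a(v')-\delta\geq|w|-2\delta\geq(1-2/c_p)\,|w|+2(e-m).
\]
If $e>m$, then $e\geq 2m$ and we are done.

Suppose that $e=m$. Choose $\tau\in H$ of order $m$ with $\theta(\tau)$ a primitive $m$-th root of unity. Its eigenvalues on $V(G)$ are the $\theta(\tau)^{w_i}$. By Proposition~\ref{prop:interp}, at least $h-1$ of the $w_i$ are nonzero. A nonzero $w_i$ divisible by $m$ contributes at least $1$ to $|w|/m$. By Lemma~\ref{lemma:tame}~(3), the $w_i$ not divisible by $m$ contribute at least $1/13$ each on average. So $|w|/m\geq(h-1)/13$, and (\ref{eq:61}) gives $a(v')-\delta\geq m=e$.

\subsection{Necessity}
Let $\tau$ be tame of order $m$, and let $\zeta$ be given. The ring $R'$ contains the $m$-th roots of unity, and $\tau$ fixes them. So the local ring $\cO$ of $\cG'$ at the origin of the closed fiber has a regular system of parameters $y_0,\dots,y_g$ with $\tau y_i=\zeta^{b_i}y_i$.

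Let $\mathfrak p:=(y_i;\ b_i\neq 0)$. This prime ideal has height $\geq 2$ by Lemma~\ref{lemma:tame}~(1). The element $\tau$ acts trivially on the associated graded ring of $\cO/\mathfrak p$, hence on $\cO/\mathfrak p$. In particular $s'\in\mathfrak p$.

Let $v'$ be the normalized monomial valuation of $\cO_{\mathfrak p}$ with weights proportional to the nonzero $b_i$. It is vertical and exceptional, and $a(v';P',0)\leq\sum_ib_i$. Its residue field is generated over that of $\mathfrak p$ by Laurent monomials of weight zero, which $\tau$ fixes. So $\tau\in H$, and $m$ divides $e$. By (\ref{eq:hurwitz}), $a(v;P,0)\leq\age(\tau,\zeta)$. This proves the criterion.

\subsection{Proof of (a) and (b)}
By Lemma~\ref{lemma:tame}~(2) and $b_0\neq 0$, we have $\age(\tau,\zeta)>n(\tau)/6$. This proves (a).

For (b), write $\Gamma_0$ as the semidirect product of a normal $p$-subgroup and a cyclic group $C$ of order prime to $p$. Every tame element is conjugate to an element of $C$. Passing to $K(s^{1/55440})$ replaces $C$ by its subgroup $C_1$ of $55440$-th powers, and changes $G$ only by an extension of the ground field.

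Let $1\neq\tau\in C_1$, let $\ell$ be a prime dividing its order, and let $\tau_1$ generate the Sylow $\ell$-subgroup of $C$, of order $\ell^a$. Then $\ell^a$ does not divide $55440=16\cdot 9\cdot 5\cdot 7\cdot 11$, so $\varphi(\ell^a)\geq 12$. By Lemma~\ref{lemma:tame}~(1), $\tau_1$ has at least $6$ eigenvalues of order $\ell^a$ on $V(G)$. Since $\tau_1^{\ell^{a-1}}$ is a power of $\tau$, we get $n(\tau)\geq 6$. Now (a) applies. \qed

\section{Examples}\label{sec:examples}

Let $k$ be algebraically closed of characteristic $p>0$, and $R:=k[[s]]$. Let $\cJ$ be a smooth separated group $S$-scheme with connected fibers and generic fiber $A$, and let $v$ be the valuation of its closed fiber. Then $v'$ is the valuation of the closed fiber of $\cJ\times_SS'$, and $e$ and $\delta$ are those of $R'/R$. Suppose that $\omega$ is $s^c$ times a generator of the invariant $g$-forms on $\cJ$, up to a unit. Then $a(v')=ec$, and (\ref{eq:down}) gives
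\begin{equation}\label{eq:example}
a(v;P,P_{\red})=c-\delta/e.
\end{equation}

\begin{example}\label{ex:odd}
Let $p$ be odd, and let $A$ be the Jacobian of the curve
\[
y^2=x^p-x-s^{1-2p},
\]
so that $g=(p-1)/2$. Let $K':=K(z)$ with $z^p-z=s^{1-2p}$. Then $e=p$ and $\delta=(p-1)(2p-1)$. Over $K'$ the curve becomes $y^2=u^p-u$ with $u=x-z$. So $A$ acquires good reduction, $\Gamma=\bZ/p\bZ$ acts faithfully on $G$, and $\omega=\bigwedge_{i=0}^{g-1}x^idx/y$.

The substitution $X=s^2x$, $Y=s^py$ gives the equation $Y^2=X^p-s^{2p-2}X-s$. It defines a projective curve over $S$ with geometrically integral fibers. Let $\cJ$ be its $\op{Pic}^0$. The invariant forms of $\cJ$ have the basis $X^idX/Y$ $(0\leq i<g)$, and $x^idx/y=s^{p-2-2i}X^idX/Y$. So $c=g^2$, and (\ref{eq:example}) becomes
\[
a(v;P,P_{\red})=g^2-4g+\frac{p-1}{p}.
\]
This is negative for $p=3,5,7$. For these primes $(P,P_{\red})$ is not log canonical.

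For $p\geq 61$, on the other hand, $\Gamma_0$ has no tame element, and $P$ is a minimal model by Theorem~\ref{thm:terminal}. Here $\Gamma$ acts on $P'$ with a nonempty finite set of fixed points, and $P$ has depth $2$ at their images by \cite{Fog81}. Thus the Cohen--Macaulay property in Theorem~\ref{thm:MN} does not survive wild ramification.
\end{example}

\begin{example}
Let $p=2$, and let $A$ be the elliptic curve $y^2+y=x^3+s^{-5}$. It acquires good reduction over $K':=K(z)$ with $z^2+z=s^{-5}$, and $\Gamma$ acts on $G$ by $\pm1$. We have $e=2$, $\delta=5$ and $\omega=dx$. Let $\cJ$ be the smooth locus of the Weierstrass model $Y^2+s^3Y=X^3+s$, where $X=s^2x$ and $Y=s^3y$. Its invariant form is $dX/s^3=s^{-1}dx$, so $c=1$ and $a(v;P,P_{\red})=-3/2$.
\end{example}

\begin{rem}
In Example~\ref{ex:odd} the log discrepancy of $v$ is positive for all $p\geq 11$. We do not know whether Theorem~\ref{thm:main} holds for $11\leq p\leq 31$.
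\end{rem}

\end{document}
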